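\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\IIP}{\mathrm{IIP}}
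\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\Rcc}{\mathrm{R}}
\newcommand{\suprank}{\operatorname{rank}_0}
\newcommand{\tn}[1]{\|#1\|_{\T}}

\title{No Polylog-Cost Protocol for Real Point--Line Incidence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Alice holds one of $2^n$ points in the real plane, Bob holds one of $2^n$ lines, and they want to know whether the point is on the line. We construct an arrangement for which this takes $\tilde\Theta(n^{1/3})$ bits of randomised communication. The best previous lower bound for any arrangement was $\Omega(\log n)$, due to G\"o\"os, Harms, Richter, and Sofronova (2026). They asked whether a problem of constant support-rank can have randomised complexity $n^{\Omega(1)}$. Our result shows that it can, already at support-rank~$3$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

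\section{Introduction}

Fix a set $\cP$ of at most $2^n$ points and a set $\cL$ of at most $2^n$ lines in $\R^2$. Alice receives a point $(x,y)\in\cP$ and Bob receives a line $(a,b)\in\cL$. For the worst choice of $\cP$ and $\cL$, how much must they communicate to decide whether
\[
y=ax+b\,?
\]
We call this $n$-bit problem $\PL_{\cP,\cL}$, and we write $\Rcc$ for public-coin randomised communication complexity with error $1/3$.

The integer grid is fully understood. Fingerprinting modulo a random small prime costs $O(\log n)$ bits~\cite{CLV19}. G\"o\"os, Harms, Richter, and Sofronova~\cite{GHRS26} proved a matching lower bound, as had been conjectured in the weaker form $\omega(1)$ in~\cite{CHHS23}. A stronger lower bound must therefore come from a different arrangement. Goh and Hatami~\cite{GH26} have since studied grids of algebraic integers, and theirs turn out to be easier: they admit constant-cost protocols. To our knowledge, it has remained possible that $O(\log n)$ bits suffice for every arrangement. We show that some arrangements are exponentially harder.

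\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there are a set $\cP$ of at most $2^n$ points and a set $\cL$ of at most $2^n$ lines in $\R^2$ such that
\[
\Omega\big(n^{1/3}/\log^{2/3}n\big)\;\le\;\Rcc(\PL_{\cP,\cL})\;\le\;O\big(n^{1/3}\log^{1/3}n\big).
\]
\end{theorem}

The lower bound is proved by the discrepancy method, so it also holds for quantum protocols with prior entanglement. The upper bound shows that our analysis of this particular arrangement loses at most a factor of $\log n$. See Table~\ref{tab} for a comparison with earlier results.

\paragraph{Techniques.}
Like~\cite{GHRS26}, we show that the players cannot tell $y=ax+b$ from $y=ax+b+d$ for a suitable offset $d$. To prove a lower bound of $\Omega(k)$, one has to defeat fingerprinting modulo every prime below $2^k$. Over the integers, this forces $d$ to be divisible by all these primes. Such a $d$ has about $2^k$ bits, which is why the bound of~\cite{GHRS26} is logarithmic.

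We keep $d$ short and remove the primes instead. Our coordinates involve $O(k)$ nested square roots
\[
t_i=\sqrt{2+\sqrt{2+\cdots+\sqrt{2+c_i}}}\,,
\]
chosen so that the ring they generate has no homomorphism to a field of odd order below $2^k$. The rank of this ring may be exponential in $k$, so we cannot afford to use all of it. We use only $O(k\log k)$ powers of individual $t_i$'s, together with their pairwise products. The main step is to show that this small piece of the ring already rules out all protocols, and not only those that come from homomorphisms:

\begin{quote}
\emph{Offset Lemma (Lemma~\ref{lem:offset}, informal):} For every additive character $\chi$, either the matrix $[\chi(ax)]_{x,a}$ has exponentially small normalised norm, or $\chi(d)$ is exponentially close to~$1$.
\end{quote}

The proof of the lower bound is elementary. It combines the pigeonhole principle with B\'ezout's identity, and it needs no estimates on the distribution of primes.

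\begin{table}[t]
\centering
\begin{tabular}{l l l l}
\toprule
\textbf{Task} & \textbf{Coordinates} & $\Rcc$ & \textbf{Reference}\\
\midrule
$y=ax+b$ & bounded algebraic integers & $O(1)$ & \cite{GH26}\\
$y=ax+b$ & integers & $\Theta(\log n)$ & \cite{CLV19,GHRS26}\\
$y=ax+b$ & nested square roots & $\tilde\Theta(n^{1/3})$ & This paper (Theorem~\ref{thm:main})\\
$y\ge ax+b$ & integers & $\Theta(n)$ & \cite{ACHS24}\\
\bottomrule
\end{tabular}
\caption{Randomised complexity of planar problems with $2^{O(n)}$ inputs per player. The first three have support-rank at most $3$ after negation. The last has sign-rank $3$ but exponential support-rank.}
\label{tab}
\end{table}

\subsection{Consequences for Rank Measures}

The \emph{support-rank} $\suprank(f)$ of a boolean matrix $f$ is the least rank of a real matrix whose zeros are exactly the zeros of $f$. It is also known as nondeterministic rank~\cite{dW03}. The matrix with entries $ax+b-y$ has rank at most $3$, so $\suprank(\neg\PL_{\cP,\cL})\le3$ for every arrangement.

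G\"o\"os et al.\ obtained the first problem with constant support-rank and unbounded randomised complexity. They asked whether the complexity of such a problem can be as large as $n^{\Omega(1)}$~\cite[Open Problem~3]{GHRS26}. Theorem~\ref{thm:main} answers this.

\begin{corollary}\label{cor:rank}
There is a total $n$-bit problem $f$ with $\suprank(f)\le3$ and $\Rcc(f)\ge n^{1/3-o(1)}$. Moreover, $f$ has discrepancy at most $2^{-n^{1/3-o(1)}}$.
\end{corollary}

The constant $3$ cannot be lowered, because problems of support-rank $2$ reduce to \textsc{Equality}~\cite{GHRS26}. Separations of polynomial strength were previously known for the more permissive \emph{sign-rank}~\cite{HHL20,ACHS24}, where the players test an inequality. Corollary~\ref{cor:rank} shows that a single equation is enough.

\subsection{Higher Dimensions and Integer Inner Product}

Our lower bound scales linearly with the dimension, even when the total input length is held fixed.

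\begin{theorem}\label{thm:hyper}
For every sufficiently large $n$ and every $1\le s\le n^{1/3}$, there are at most $2^n$ points and at most $2^n$ hyperplanes in $\R^{s+1}$ whose incidence problem has randomised complexity $\Omega(s\cdot n^{1/3}/\log^{2/3}n)$.
\end{theorem}

The same argument applies over the integers. In \textsc{Integer Inner Product} ($\IIP^r_n$), each player holds a vector of $r$ signed $n$-bit integers, and they must decide whether the two vectors are orthogonal. An $\Omega(r\log n)$ lower bound was proved in~\cite[Corollary~4]{GHRS26} for $3\le r\le n^{\epsilon}$, and the authors suspected that the upper limit on $r$ is unnecessary. We remove it.

\begin{theorem}\label{thm:iip}
$\Rcc(\IIP^r_n)=\Omega(r\log n)$ for all sufficiently large $n$ and all $r\ge3$.
\end{theorem}

Fingerprinting costs $O(r\log(n+\log r))$ bits, so this is tight whenever $r\le2^{n^{O(1)}}$.

\subsection{Related Work and Open Problems}

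The closest earlier work is~\cite{GHRS26}. From it we take the idea of comparing an incidence with its vertical shift, and the division of frequencies into major and minor arcs. Number fields were brought to this problem by Goh and Hatami~\cite{GH26}, for the opposite purpose. They use fields of large degree and small discriminant to get a constant-cost randomised protocol for a problem that needs $\Omega(n)$ \textsc{Equality} queries. Adibelli and Tomon~\cite{AT26} extended their construction to hyperplanes.

Our irreducibility test (Claim~\ref{clm:irr}) is a special case of a known criterion for iterates of quadratic polynomials~\cite{JB12}. Theorems~\ref{thm:hyper} and~\ref{thm:iip} use the generalised discrepancy method (see~\cite{LS09}) together with a standard Fourier cutoff. Wang~\cite{Wan26} recently used a cutoff of the same kind in lower bounds for integer matrix singularity.

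We do not reach a linear lower bound, and our coordinates are irrational. This leaves two questions.

\begin{problem}
Is there an $n$-bit problem $f$ with $\suprank(f)=O(1)$ and $\Rcc(f)=\Omega(n)$?
\end{problem}

\begin{problem}
Can Theorem~\ref{thm:main} hold for rational points and lines? By fingerprinting, the coordinates would need $2^{n^{\Omega(1)}}$ bits.
\end{problem}

\section{Proof Overview}\label{sec:overview}

Let $k$ be a large integer and put $M\coloneqq2^k$. We will build an arrangement of size $2^{O(k^3\log^2k)}$ that requires $\Omega(k)$ bits. It is described by a list of $m=O(k\log k)$ real \emph{generators} $g_1,\ldots,g_m$. The hard distributions are as follows.
\begin{itemize}[label=$-$,noitemsep]
\item Let $\bm x$ and $\bm a$ be independent random integer combinations of the $g_j$, with $O(k)$-bit coefficients.
\item Let $\bm b$ be uniform in a large box of integer combinations of the products $g_ig_j$.
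\item Give Bob the line $(\bm a,\bm b)$. Give Alice the point $(\bm x,\bm a\bm x+\bm b)$ in $\cD_1$, and the point $(\bm x,\bm a\bm x+\bm b+M)$ in $\cD_0$.
\end{itemize}
The box has $m^2$ sides of length $2^{O(k)}$, which accounts for the size of the arrangement. Our goal is to show that $|\cD_1(R)-\cD_0(R)|\le O(M^{-1/2})$ for every rectangle $R$. Fourier analysis in the vertical direction reduces this to a statement about one frequency at a time (Section~\ref{sec:rect}). In this section we choose the generators and prove that statement from two technical lemmas.

\subsection{Notation}\label{sec:notation}

Logarithms are in base $2$, and $[H]\coloneqq\{0,1,\ldots,H-1\}$. For $t\in\T\coloneqq\R/\Z$, let $e(t)\coloneqq e^{2\pi it}$ and let $\tn t$ be the distance from $t$ to the nearest integer. For a polynomial $h\in\Z[X]$, let $\|h\|_1$ be the sum of the absolute values of its coefficients.

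A \emph{generator list} is a vector $g\in\R^m$ with $g_1=1$. Its entries may be linearly dependent over $\Q$, and they may repeat. It defines two additive subgroups of $\R$,
\[
V\coloneqq\{u\cdot g: u\in\Z^m\}\qquad\text{and}\qquad\Lambda\coloneqq\sum_{i,j}\Z\,g_ig_j .
\]
The group $\Lambda$ contains $V$ and all products of two elements of $V$. A \emph{frequency} is any group homomorphism $\theta\colon\Lambda\to\T$; no continuity is assumed.

Given an integer $H$, let $K_\theta$ be the matrix with rows and columns indexed by $[H]^m$ and entries
\[
K_\theta(u,v)\coloneqq H^{-m}\,e\big(\theta((u\cdot g)(v\cdot g))\big).
\]
The \emph{bias} $\beta(\theta)\le1$ is the operator norm of $K_\theta$. Finally, we say that $\zeta\in V$ is \emph{$\eta$-null} (for $\theta$) if
\[
\tn{\theta(\zeta g_j)}\le\eta\qquad\text{for all }j=1,\ldots,m.
\]

\subsection{Choosing the Generators}

The offset $M$ takes care of the prime $2$. Each odd prime below $M$ is handled by one of the following polynomials.

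\begin{lemma}[Cover Lemma]\label{lem:cover}
Let $I\coloneqq18k-1$. There are monic polynomials $f_1,\ldots,f_I\in\Z[X]$, of degrees $D_1,\ldots,D_I$, with the following properties.
\begin{enumerate}[label={\upshape(C\arabic*)},leftmargin=3.5em,noitemsep]
\item\label{C1} $D_i$ is a power of two, $2\le D_i\le36k/i$, and $\|f_i\|_1\le M^{37}$.
\item\label{C2} $f_i$ has a real root $t_i$, obtained from an integer by $\log D_i$ applications of $t\mapsto\sqrt{2+t}$.
\item\label{C3} For every odd prime $p<M$ there is an $i$ such that $f_i$ is irreducible modulo $p$ and $p^{D_i}\ge M$.
\end{enumerate}
\end{lemma}

Small primes need polynomials of high degree, but there are few small primes. Large primes are numerous, but polynomials of low degree suffice for them. This trade-off keeps the total degree at $O(k\log k)$. We prove the lemma in Section~\ref{sec:cover}.

Our generator list and coefficient range are
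\begin{equation}\label{eq:gens}
g\coloneqq\big(t_i^{\,j}\;:\;1\le i\le I,\ 0\le j\le2D_i-2\big)\qquad\text{and}\qquad H\coloneqq M^{44},
\end{equation}
where the list starts with $t_1^0=1$. By \ref{C1}, its length is $m\le72k\sum_{i\le I}1/i=O(k\log k)$.

\subsection{Technical Lemmas}

The next lemma is the heart of the lower bound. It says that a frequency with noticeable bias cannot detect the offset.

\begin{lemma}[Offset Lemma]\label{lem:offset}
Let $k$ be sufficiently large, and let $g$ and $H$ be as in \eqref{eq:gens}. Every frequency $\theta$ satisfies
\[
\beta(\theta)\le\sqrt{3/M}\qquad\text{or}\qquad\tn{\theta(M)}\le1/M.
\]
\end{lemma}

Suppose for a moment that $\theta$ comes from reducing a ring modulo an ideal of index less than $M$. Then any $M$ ring elements would include two whose difference lies in the ideal. The following lemma, proved in Section~\ref{sec:collision}, shows that every biased frequency has an approximate version of this property.

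\begin{lemma}[Collision Lemma]\label{lem:collision}
Let $g\in\R^m$ be any generator list, and let $M\ge2$ and $H\ge2mM$ be any integers. Suppose that $\beta(\theta)>\sqrt{3/M}$. Then every set $W\subseteq[M]^m$ with $|W|\ge M$ contains distinct vectors $w,w'$ such that $(w-w')\cdot g$ is $(2M/H)$-null.
\end{lemma}

\subsection{Proof of Offset Lemma}

We take $k$ large enough that $36k\le M$ and $H\ge2mM$. Suppose $\beta(\theta)>\sqrt{3/M}$. Put $\eta\coloneqq2M/H=2M^{-43}$, and write \emph{null} for $\eta$-null. By the choice of generators and the additivity of $\theta$,
\begin{equation}\label{eq:null}
\tn{\theta(\zeta\,h(t_i))}\le\eta\,\|h\|_1\qquad\text{whenever $\zeta$ is null, $h\in\Z[X]$, and $\deg h\le2D_i-2$.}
\end{equation}
We will first find a null integer $q$, and then remove its odd prime factors.

\paragraph{Finding a null integer.}
Apply Collision Lemma to $W=\{(j,0,\ldots,0):j\in[M]\}$. Since $g_1=1$, we obtain a null integer $q$ with $1\le q<M$.

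\paragraph{Removing one odd prime.}
Let $p$ be an odd prime dividing $q$. Let $p^\nu$ be the largest power of $p$ dividing $q$, and put $q_p\coloneqq q/p^\nu$. We claim that
\begin{equation}\label{eq:qp}
\tn{\theta(q_p)}\le M^{39}\eta.
\end{equation}
Take the index $i$ that \ref{C3} provides for $p$, and drop it from the notation: $f\coloneqq f_i$, $D\coloneqq D_i$, $t\coloneqq t_i$. Let $W$ consist of all vectors that have entries in $[p]$ at the positions of $t^0,\ldots,t^{D-1}$ and are zero elsewhere. Then $W\subseteq[M]^m$ and $|W|=p^D\ge M$. Collision Lemma gives a nonzero polynomial $\alpha\in\Z[X]$ of degree less than $D$, with coefficients in $(-p,p)$, such that $\alpha(t)$ is null.

The polynomial $\alpha$ is nonzero modulo $p$, so it is a unit in the field $\F_p[X]/(f)$. It is then also a unit in $(\Z/p^\nu\Z)[X]/(f)$, because $p$ is nilpotent in that ring. Let $\sigma$ be its inverse, of degree less than $D$. Dividing $\alpha\sigma-1$ by the monic polynomial $f$ over $\Z/p^\nu\Z$ leaves no remainder, and the quotient $\gamma$ has degree at most $D-2$. Lift $\sigma$ and $\gamma$ to polynomials with coefficients in $[p^\nu]$. Then
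\begin{equation}\label{eq:bezout}
\alpha\sigma-1-f\gamma=p^\nu\rho\qquad\text{for some $\rho\in\Z[X]$ with $\deg\rho\le2D-2$.}
\end{equation}
We have $\|\alpha\|_1\le Dp$ and $\|\sigma\|_1,\|\gamma\|_1\le Dp^\nu$. Together with \ref{C1} and $D,p\le M$, this gives
\[
\|\rho\|_1\le D^2p+1+D\|f\|_1\le2M^{38}.
\]
Evaluate \eqref{eq:bezout} at $t$, where $f$ vanishes, and multiply by $q_p$. We get the identity of real numbers
\[
q_p=\alpha(t)\cdot q_p\sigma(t)-q\cdot\rho(t).
\]
Both $\alpha(t)$ and $q$ are null, so \eqref{eq:null} applies to both terms:
\[
\tn{\theta(q_p)}\le\eta\big(q_p\|\sigma\|_1+\|\rho\|_1\big)\le\eta\big(Dq+2M^{38}\big)\le M^{39}\eta.
\]
This proves \eqref{eq:qp}.

\paragraph{Combining the primes.}
Let $p$ range over the odd prime divisors of $q$. There are at most $k$ of them, and possibly none. For each, choose $n_p\in[p^\nu]$ with $n_pq_p\equiv M\pmod{p^\nu}$. Then $\sum_pn_pq_p\equiv M$ modulo the odd part of $q$. The largest power of two dividing $q$ divides every $q_p$, and it divides $M$ because $q<M$. Hence
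\[
\sum_pn_pq_p-M=n_0q\qquad\text{for some }n_0\in\Z.
\]
Since $0\le n_pq_p<q$, we have $|n_0|\le M$. Using \eqref{eq:qp} and $\tn{\theta(q)}\le\eta$, we conclude that
\[
\tn{\theta(M)}\le kM\cdot M^{39}\eta+M\eta\le M^{41}\eta=2/M^2\le1/M.\tag*{\qedsymbol}
\]

\section{Proofs of Cover Lemma and Collision Lemma}

\subsection{Proof of Cover Lemma}\label{sec:cover}

A random polynomial of degree $D$ is irreducible modulo $p$ with probability about $1/D$, which is too small for us. We need a family in which this probability is constant. Define $P_0\coloneqq X$ and $P_{\ell+1}\coloneqq P_\ell^2-2$. Thus $P_\ell$ is the $\ell$-fold iterate of $X^2-2$, and it is monic of degree $2^\ell$. Since $\|P_{\ell+1}\|_1+1\le\|P_\ell\|_1^2+3\le(\|P_\ell\|_1+1)^2$, induction gives $\|P_\ell\|_1<2^{2^\ell}$.

Call an integer $c$ \emph{good} for an odd prime $p$ if $2+c$ and $2-c$ are both quadratic non-residues modulo $p$.

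\begin{claim}\label{clm:irr}
If $c$ is good for $p$, then $P_\ell-c$ is irreducible modulo $p$ for every $\ell\ge0$.
\end{claim}

\begin{proof}
In an algebraic closure of $\F_p$, put $\tau_0\coloneqq c$ and choose $\tau_{j+1}$ with $\tau_{j+1}^2=2+\tau_j$. We show by induction that $E_j\coloneqq\F_p(\tau_j)$ has degree $2^j$ and that both $2+\tau_j$ and $2-\tau_j$ are non-squares in $E_j$. For $j=0$ this is the hypothesis.

If it holds for $j$, then $E_{j+1}=E_j(\tau_{j+1})$ is a quadratic extension of $E_j$. The norm of $2\pm\tau_{j+1}$ to $E_j$ is $4-\tau_{j+1}^2=2-\tau_j$, a non-square. The norm of a square is a square, so $2\pm\tau_{j+1}$ are non-squares in $E_{j+1}$. This completes the induction. Finally, $\tau_\ell$ is a root of $P_\ell-c$ and has degree $2^\ell$ over $\F_p$.
\end{proof}

\begin{claim}\label{clm:good}
For every odd prime $p<M$, a uniformly random $\bm c\in[M]$ is good for $p$ with probability at least $1/12$.
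\end{claim}

\begin{proof}
Let $\lambda$ be the Legendre symbol modulo $p$. Note that $\sum_{u\ne0}\lambda(u(4-u))=\sum_{u\ne0}\lambda(4/u-1)=-\lambda(-1)$. Substituting $u=2+c$, the number of good residue classes is
\[
\frac14\sum_{u\in\F_p\setminus\{0,4\}}(1-\lambda(u))(1-\lambda(4-u))=\frac{(p-2)+1+1-\lambda(-1)}4\ge\frac p6 .
\]
Each class contains at least $\lfloor M/p\rfloor\ge M/(2p)$ elements of $[M]$.
\end{proof}

Now choose $\bm c_1,\ldots,\bm c_I\in[M]$ independently and uniformly. Fix an odd prime $p<M$. The number of indices $i\le18\log p$ is at least $17\log p$, and all of them are at most $I$. By Claim~\ref{clm:good}, the probability that none of the corresponding $\bm c_i$ is good for $p$ is at most $(11/12)^{17\log p}\le p^{-2}$. Since $\sum_{p\ge3}p^{-2}<1$, we can fix $c_1,\ldots,c_I$ so that every odd prime $p<M$ has a good $c_i$ with $i\le18\log p$.

Let $D_i=2^{\ell_i}$ be the least power of two that is at least $18k/i$, and set $f_i\coloneqq P_{\ell_i}-c_i$. Then $2\le D_i\le36k/i$ and $\|f_i\|_1\le2^{D_i}+M\le M^{37}$, which is \ref{C1}. Applying $t\mapsto\sqrt{2+t}$ to $c_i\ge0$ a total of $\ell_i$ times gives a real root of $f_i$, which is \ref{C2}. If $c_i$ is good for $p$ and $i\le18\log p$, then $f_i$ is irreducible modulo $p$ by Claim~\ref{clm:irr}, and $p^{D_i}\ge p^{k/\log p}=M$. This is \ref{C3}.\qed

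\subsection{Proof of Collision Lemma}\label{sec:collision}

Put $\eta\coloneqq M/H$. Suppose that $(w-w')\cdot g$ is not $2\eta$-null for any distinct $w,w'\in W$. We will show that $\beta(\theta)^2\le3/M$.

For $u,u'\in[H]^m$, write $\zeta\coloneqq(u-u')\cdot g$. Then
\[
(K_\theta K_\theta^*)(u,u')=H^{-m}\prod_{j=1}^m\E_{v_j\in[H]}\big[e(v_j\,\theta(\zeta g_j))\big].
\]
The $j$-th factor is a normalised geometric series, so its modulus is at most $\min\{1,\,1/(2H\tn{\theta(\zeta g_j)})\}$. If $\zeta$ is not $\eta$-null, the product therefore has modulus at most $1/(2H\eta)=1/(2M)$. The operator norm of a Hermitian matrix is at most its largest absolute row sum, so
\begin{equation}\label{eq:rowsum}
\beta(\theta)^2\le\max_u\frac{|S_u|}{H^m}+\frac1{2M},\qquad\text{where}\quad S_u\coloneqq\{u'\in[H]^m:(u-u')\cdot g\text{ is $\eta$-null}\}.
\end{equation}
For each $u$, the translates $S_u+w$ with $w\in W$ are pairwise disjoint. Indeed, if $u'+w=u''+w'$ with $u',u''\in S_u$, then $w-w'=(u-u')-(u-u'')$. So $(w-w')\cdot g$ is $2\eta$-null, which forces $w=w'$. All the translates lie in $[H+M]^m$, and $H\ge2mM$. Hence
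\[
\frac{|S_u|}{H^m}\le\frac{(1+M/H)^m}{|W|}\le\frac2M .
\]
Substituting this into \eqref{eq:rowsum} completes the proof.\qed

\section{Communication Bounds}

We set up all three lower bounds at once. Fix a generator list $g$, an integer $H$, a dimension $s\ge1$, and a nonzero offset $d\in\Lambda$. Let $\cX\coloneqq\{u\cdot g:u\in[H]^m\}$. A pair $(\cB,\cY)$ of finite nonempty subsets of $\Lambda$ is \emph{admissible} if $|\cY|\le4|\cB|$ and
\[
\langle a,x\rangle+b+z\in\cY\qquad\text{for all }a,x\in\cX^s,\ b\in\cB,\ z\in\{0,d\}.
\]
For such a pair, let $\Inc$ be the problem in which Alice holds $(x,y)\in\cX^s\times\cY$, Bob holds $(a,b)\in\cX^s\times\cB$, and the answer is $1$ iff $y=\langle a,x\rangle+b$. This is a point--hyperplane incidence problem in $\R^{s+1}$.

Choose $\bm u_1,\ldots,\bm u_s,\bm v_1,\ldots,\bm v_s\in[H]^m$ and $\bm b\in\cB$ independently and uniformly. Put $\bm x\coloneqq(\bm u_l\cdot g)_{l=1}^s$ and $\bm a\coloneqq(\bm v_l\cdot g)_{l=1}^s$. For $z\in\Lambda$, define
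\[
\bm J_z\coloneqq\big((\bm x,\langle\bm a,\bm x\rangle+\bm b+z),\,(\bm a,\bm b)\big).
\]
By admissibility, $\bm J_0$ is always a $1$-input and $\bm J_d$ is always a $0$-input. For other values of $z$, the pair $\bm J_z$ may fall outside the domain of $\Inc$, in which case it belongs to no rectangle.

\subsection{From Rectangles to Frequencies}\label{sec:rect}

\begin{lemma}[Rectangle Lemma]\label{lem:rect}
Let $\omega\colon\Lambda\to\C$ be absolutely summable, and put $\tilde\omega(\theta)\coloneqq\sum_z\omega(z)e(\theta(z))$. Every rectangle $R$ of $\Inc$ satisfies
\[
\Big|\sum_{z\in\Lambda}\omega(z)\Pr[\bm J_z\in R]\Big|\le2\sup_\theta|\tilde\omega(\theta)|\,\beta(\theta)^s .
\]
\end{lemma}

\begin{proof}
The group $\Lambda$ is finitely generated and torsion-free, so it is isomorphic to some $\Z^{r}$. The frequencies thus form a torus $\T^{r}$, which we equip with its uniform probability measure. For a finitely supported $F\colon\Lambda\to\R$, let $\hat F(\theta)\coloneqq\sum_yF(y)e(-\theta(y))$. Then $F(y)=\int\hat F(\theta)e(\theta(y))\,d\theta$ and $\int|\hat F|^2\,d\theta=\sum_yF(y)^2$.

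Write $R=A\times A'$. For $x,a\in\cX^s$, let $F_x$ be the indicator of $\{y:(x,y)\in A\}\subseteq\cY$, and let $G_a$ be the indicator of $\{b:(a,b)\in A'\}\subseteq\cB$. Fourier inversion gives
\[
\Pr[\bm J_z\in R]=\frac1{|\cB|}\,\E\Big[\sum_bF_{\bm x}(\langle\bm a,\bm x\rangle+b+z)\,G_{\bm a}(b)\Big]=\frac1{|\cB|}\int e(\theta(z))\,\Phi(\theta)\,d\theta,
\]
where
\[
\Phi(\theta)\coloneqq\E\Big[\hat F_{\bm x}(\theta)\,\overline{\hat G_{\bm a}(\theta)}\,e\big(\theta(\langle\bm a,\bm x\rangle)\big)\Big].
\]
Consider the matrix with entries $H^{-ms}e(\theta(\langle a,x\rangle))$, indexed by $(u_1,\ldots,u_s)$ and $(v_1,\ldots,v_s)$. It equals $K_\theta^{\otimes s}$, so its norm is $\beta(\theta)^s$. Therefore
\[
|\Phi(\theta)|\le\beta(\theta)^s\big(\E|\hat F_{\bm x}(\theta)|^2\big)^{1/2}\big(\E|\hat G_{\bm a}(\theta)|^2\big)^{1/2}.
\]
The sum in the statement equals $|\cB|^{-1}\int\tilde\omega\,\Phi\,d\theta$. By Cauchy--Schwarz and Parseval, its modulus is at most
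\[
\frac{\sqrt{|\cY|\,|\cB|}}{|\cB|}\cdot\sup_\theta|\tilde\omega(\theta)|\,\beta(\theta)^s,
\]
and the first factor is at most $2$.
\end{proof}

\subsection{Point--Line Incidence}\label{sec:pl}

Let $g$ and $H$ be as in \eqref{eq:gens}, and let $d\coloneqq M$. We first find a small admissible pair, using the usual pigeonhole argument on the growth of boxes.

\begin{lemma}\label{lem:size}
For sufficiently large $k$ and every $s\le M$, there is an admissible pair for which each player of $\Inc$ has at most $2^{O(km(m+s))}$ inputs.
\end{lemma}

\begin{proof}
Let $L\coloneqq sH^2$, so that $2^{88k}\le L\le2^{89k}$. For $\ell\ge1$, define
\[
\cB_\ell\coloneqq\Big\{\sum_{i,j}w_{ij}\,g_ig_j\;:\;w_{ij}\in[\ell L]\Big\}.
\]
For $a,x\in\cX^s$ and $z\in\{0,M\}$, the number $\langle a,x\rangle+z$ is a combination of the $g_ig_j$ with integer coefficients between $0$ and $s(H-1)^2+M\le L$. Adding it therefore maps $\cB_\ell$ into $\cB_{\ell+1}$.

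We have $|\cB_{L+1}|\le((L+1)L)^{m^2}=2^{O(km^2)}$. For large $k$ this is less than $4^L$, so some $\ell\le L$ satisfies $|\cB_{\ell+1}|\le4|\cB_\ell|$. The pair $(\cB_\ell,\cB_{\ell+1})$ is admissible. Each player has at most $H^{ms}|\cB_{L+1}|=2^{O(km(m+s))}$ inputs.
\end{proof}

Given $n$, we set
\begin{equation}\label{eq:k}
k\coloneqq\big\lfloor\epsilon\,n^{1/3}/\log^{2/3}n\big\rfloor
\end{equation}
for a small constant $\epsilon>0$. Since $m=O(k\log k)$, we have $km^2=O(\epsilon^3n)$, and $kms=O(\epsilon^2n)$ for all $s\le n^{1/3}$. So for $\epsilon$ small enough and $n$ large, Lemma~\ref{lem:size} gives each player at most $2^n$ inputs, for every $s\le n^{1/3}$.

The arrangement of Theorem~\ref{thm:main} is the case $s=1$, namely $\cP\coloneqq\cX\times\cY$ and $\cL\coloneqq\cX\times\cB$. We use the discrepancy method in the following form.

\begin{fact}[\cite{RY20,LS09}]\label{fact:disc}
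Let $\cD_0$ and $\cD_1$ be distributions supported on $f^{-1}(0)$ and $f^{-1}(1)$, respectively. If $|\cD_1(R)-\cD_0(R)|\le\delta$ for every rectangle $R$, then $\Rcc(f)\ge\Omega(\log(1/\delta))-O(1)$. The same bound holds for bounded-error quantum protocols with prior entanglement.
\end{fact}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}, and of Corollary~\ref{cor:rank}]
Let $\cD_1$ and $\cD_0$ be the distributions of $\bm J_0$ and $\bm J_M$. Apply Rectangle Lemma with $\omega(0)=1$, $\omega(M)=-1$, and $\omega=0$ elsewhere. Then
\[
|\tilde\omega(\theta)|=|1-e(\theta(M))|\le\min\{2,\,2\pi\tn{\theta(M)}\}.
\]
By Offset Lemma, every rectangle $R$ satisfies
\[
|\cD_1(R)-\cD_0(R)|\le2\max\big\{2\sqrt{3/M},\;2\pi/M\big\}\le7\cdot2^{-k/2}.
\]
Fact~\ref{fact:disc} gives a lower bound of $\Omega(k)=\Omega(n^{1/3}/\log^{2/3}n)$. The corollary follows by taking $f\coloneqq\neg\PL_{\cP,\cL}$.
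\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
We fingerprint modulo a random prime ideal. Let $E\coloneqq\Q(t_1,\ldots,t_I)$, let $N$ be its degree, and let $\mathcal O\supseteq\Lambda$ be its ring of integers. For a prime ideal $\fp$ above $p$, write $\deg\fp\coloneqq[\mathcal O/\fp:\F_p]$.

Every conjugate of $t_i$ is a root of $f_i$, and so has modulus at most $\|f_i\|_1\le M^{37}$. Hence, for any input, all conjugates of $z\coloneqq ax+b-y$ have modulus $2^{O(k^2)}$. If $z\ne0$, then
\begin{equation}\label{eq:norm}
\sum_{\fp\ni z}\deg\fp\le\log|\mathrm{Norm}_{E/\Q}(z)|=O(k^2N).
\end{equation}
A prime that ramifies in $E$ ramifies in some $\Q(t_i)$. It then divides the discriminant of the minimal polynomial of $t_i$, which is a nonzero integer of size $2^{O(k^3)}$. So only $O(k^4)$ primes ramify. For a large constant $C$, take the first $Ck^2$ unramified primes; they all have size $k^{O(1)}$.

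The players publicly choose one of these primes $p$ uniformly. They then choose $\fp$ above $p$ with probability $(\deg\fp)/N$; these probabilities sum to $1$ because $p$ is unramified. Alice sends $x$ and $y$ modulo $\fp$, and Bob accepts iff $z\in\fp$. He always accepts when $z=0$. When $z\ne0$, by \eqref{eq:norm} he accepts with probability at most $O(k^2N)/(Ck^2N)\le1/3$.

By \ref{C2}, the residue of $t_i$ generates an extension of $\F_p$ whose degree is a power of two and at most $D_i\le36k$. Such subfields of $\mathcal O/\fp$ are nested, so the whole image of $\Lambda$ lies in one of them. Alice's message therefore has $O(k\log p)=O(k\log k)=O(n^{1/3}\log^{1/3}n)$ bits.
\end{proof}

\subsection{Higher Dimensions and Integer Inner Product}

In dimension $s$, Rectangle Lemma raises the bias to the power $s$. The factor $1-e(\theta(d))$ gains nothing from the dimension, so we modify $\omega$ to make this factor vanish when $\theta(d)$ is small.

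\begin{claim}\label{clm:cutoff}
There are a constant $\eta_0>0$ and numbers $(\varphi_j)_{j\in\Z}$ with $\sum_j|\varphi_j|\le1/6$ such that $\sum_j\varphi_je(jt)=1-e(t)$ whenever $\tn t\le\eta_0$.
\end{claim}

\begin{proof}
For an integer $Q\ge5$, let $\kappa\colon\T\to[0,1]$ equal $1$ for $\tn t\le1/Q$, equal $0$ for $\tn t\ge2/Q$, and be linear in between. Let $\varphi_j$ be the Fourier coefficients of the Lipschitz function $\varphi(t)\coloneqq(1-e(t))\kappa(t)$. Its support has measure $4/Q$, and there $|\varphi|=O(1/Q)$ and $|\varphi'|=O(1)$. By Parseval, $\sum_j|\varphi_j|^2=O(Q^{-3})$ and $\sum_jj^2|\varphi_j|^2=O(Q^{-1})$. Applying Cauchy--Schwarz separately to $|j|\le Q$ and to $|j|>Q$ gives $\sum_j|\varphi_j|=O(1/Q)$. Take $Q$ to be a large constant and $\eta_0\coloneqq1/Q$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $g$, $H$, $s$, $d$ be arbitrary, and let $(\cB,\cY)$ be admissible. Suppose that every frequency satisfies $\beta(\theta)\le\delta$ or $\tn{\theta(d)}\le\eta_0$. Then $\Rcc(\Inc)\ge s\log(1/\delta)-O(1)$.
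\end{lemma}

\begin{proof}
Write $\mathbf 1_z$ for the indicator of $z\in\Lambda$, and let $\omega\coloneqq\mathbf 1_0-\mathbf 1_d-\sum_j\varphi_j\mathbf 1_{jd}$. By Claim~\ref{clm:cutoff}, $\tilde\omega(\theta)=0$ when $\tn{\theta(d)}\le\eta_0$, and $|\tilde\omega(\theta)|\le3$ always. So the bound in Rectangle Lemma is at most $6\delta^s$.

Consider a protocol of cost $c$ whose transcript determines its output. Let $\pi(z)\in[0,1]$ be the probability that $\bm J_z$ lies in the domain and is accepted. Correctness gives $\pi(0)\ge2/3$ and $\pi(d)\le1/3$. For each setting of the coins, the accepted inputs form a disjoint union of at most $2^c$ rectangles. Therefore
\[
\frac16\le\pi(0)-\pi(d)-\sum_j|\varphi_j|\le\Big|\sum_z\omega(z)\pi(z)\Big|\le2^c\cdot6\delta^s,
\]
and so $c\ge s\log(1/\delta)-\log36$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Use the construction of Section~\ref{sec:pl} in dimension $s$, with $k$ as in \eqref{eq:k}. Each player has at most $2^n$ inputs. For large $n$ we have $1/M\le\eta_0$, so Offset Lemma supplies the hypothesis of Lemma~\ref{lem:dim} with $d=M$ and $\delta=\sqrt{3/M}$. Hence $\Rcc(\Inc)=\Omega(sk)$.
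\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iip}]
We now use the generator list $g=(1)$, so that $\Lambda=\Z$, and we reset the parameters to
\[
s\coloneqq\lfloor r/3\rfloor,\qquad M\coloneqq\lfloor\sqrt n\rfloor,\qquad H\coloneqq2^{\lfloor n/3\rfloor},\qquad d\coloneqq M!\,.
\]
For large $n$ we have $2Md/H\le\eta_0$. In particular $d\le H^2$, so $\cB\coloneqq[sH^2]$ and $\cY\coloneqq[3sH^2]$ form an admissible pair.

Suppose $\beta(\theta)>\sqrt{3/M}$. Collision Lemma with $W=[M]$ gives an integer $1\le q<M$ with $\tn{\theta(q)}\le2M/H$. Since $q$ divides $d$, we get $\tn{\theta(d)}\le2Md/H\le\eta_0$. Lemma~\ref{lem:dim} now yields
\[
\Rcc(\Inc)\ge\tfrac s2\log(M/3)-O(1)=\Omega(r\log n).
\]
It remains to reduce $\Inc$ to $\IIP^r_n$. Alice writes $y=y_1+\cdots+y_s$ and Bob writes $b=b_1+\cdots+b_s$, using integers between $0$ and $3H^2<2^{n-1}$. The vectors
\[
(x_1,\ldots,x_s,\;y_1,\ldots,y_s,\;1,\ldots,1)\qquad\text{and}\qquad(a_1,\ldots,a_s,\;-1,\ldots,-1,\;b_1,\ldots,b_s)
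\]
have length $3s\le r$ and inner product $\langle a,x\rangle-y+b$. Padding them with zeros completes the reduction.
\end{proof}

\begin{thebibliography}{GHRS26}

\bibitem[ACHS24]{ACHS24}
Manasseh Ahmed, Tsun-Ming Cheung, Hamed Hatami, and Kusha Sareen.
Communication complexity and discrepancy of halfplanes.
In \emph{Symposium on Computational Geometry (SoCG)}, pages 5:1--5:17, 2024.

\bibitem[AT26]{AT26}
Azem Adibelli and Istv\'an Tomon.
Discrepancy of geometric incidences.
arXiv:2608.28354, 2026.

\bibitem[CHHS23]{CHHS23}
Tsun-Ming Cheung, Hamed Hatami, Kaave Hosseini, and Morgan Shirley.
Separation of the factorization norm and randomized communication complexity.
In \emph{Computational Complexity Conference (CCC)}, pages 1:1--1:16, 2023.

\bibitem[CLV19]{CLV19}
Arkadev Chattopadhyay, Shachar Lovett, and Marc Vinyals.
Equality alone does not simulate randomness.
In \emph{Computational Complexity Conference (CCC)}, pages 14:1--14:11, 2019.

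\bibitem[dW03]{dW03}
Ronald de~Wolf.
Nondeterministic quantum query and communication complexities.
\emph{SIAM Journal on Computing}, 32(3):681--699, 2003.

\bibitem[GH26]{GH26}
Marcel K. Goh and Hamed Hatami.
Communication complexity of point-line incidences over the reals.
arXiv:2606.25192, 2026.

\bibitem[GHRS26]{GHRS26}
Mika G\"o\"os, Nathaniel Harms, Florian K. Richter, and Anastasia Sofronova.
No constant-cost protocol for point--line incidence.
arXiv:2604.03805, 2026.

\bibitem[HHL20]{HHL20}
Hamed Hatami, Kaave Hosseini, and Shachar Lovett.
Sign rank vs discrepancy.
In \emph{Computational Complexity Conference (CCC)}, 2020.

\bibitem[JB12]{JB12}
Rafe Jones and Nigel Boston.
Settled polynomials over finite fields.
\emph{Proceedings of the American Mathematical Society}, 140(6):1849--1863, 2012.

\bibitem[LS09]{LS09}
Nati Linial and Adi Shraibman.
Lower bounds in communication complexity based on factorization norms.
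\emph{Random Structures \& Algorithms}, 34(3):368--394, 2009.

\bibitem[RY20]{RY20}
Anup Rao and Amir Yehudayoff.
\emph{Communication Complexity and Applications}.
Cambridge University Press, 2020.

\bibitem[Wan26]{Wan26}
Chengu Wang.
Communication complexity of integer matrix singularity.
arXiv:2610.33521, 2026.

\end{thebibliography}

\end{document}
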